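\documentclass[a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\theoremstyle{definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[Superexpanders on every closed manifold]{Superexpanders from group actions on the circle and on every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

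\begin{document}

\begin{abstract}
We prove that every closed connected manifold of dimension at least two carries a smooth volume preserving action of a finitely generated group that has spectral gap with coefficients in every Banach space of nontrivial type. The level sets of its warped cone are therefore superexpanders. On the circle we obtain the same inequality for two diffeomorphisms, one of which is a rotation. It follows that there are monotone superexpanders. No form of property (T) is used. The construction gives a single short proof of Lafforgue's theorem on the existence of expanders for all spaces of nontrivial type and of the theorem of Bourgain and Yehudayoff on the existence of monotone expanders.
\end{abstract}

\maketitle

\section{Introduction}

An expander is a sequence of larger and larger finite graphs of bounded degree that satisfy a uniform Poincar\'e inequality (see Section \ref{subsec:expanders}). Gromov \cite{Gromov} observed that this inequality rules out coarse embeddings into Hilbert space. If it holds for functions with values in any uniformly convex Banach space, the sequence is called a \emph{superexpander}. The first examples are due to Lafforgue \cite{Laf08,Laf09}. They are Cayley graphs of finite quotients of lattices with strong Banach property (T), and they satisfy the inequality in all Banach spaces of nontrivial type. Mendel and Naor \cite{MN} gave a combinatorial construction, based on the zigzag product, for the smaller class of uniformly convex spaces.

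A third source of examples is dynamics. Roe \cite{Roe} associated a metric space, the warped cone, with an action of a finitely generated group on a compact manifold. Vigolo \cite{Vigolo} showed that its level sets give an expander when the action has spectral gap, and Nowak and Sawicki \cite{NS} showed that a Banach-valued spectral gap obstructs coarse embeddings of the cone. De Laat and Vigolo \cite{dLV} and Sawicki \cite{Sawicki} obtained superexpanders in this way. De Laat and Vigolo also proved that their examples are not coarsely equivalent to those of Lafforgue, and Fisher, Nguyen and van Limbeek \cite{FNL} found continua of distinct ones. Further groups to which the method applies are provided by the work of Oppenheim \cite{Oppenheim} on $\mathrm{SL}_n(\ZZ)$, $n\geq 3$ (see also \cite{Yao}).

In these examples the gap is inherited from a Banach form of property (T), so the manifold has to carry an action of a very rigid group. This is a severe restriction. No infinite group of smooth diffeomorphisms of the circle has property (T) \cite{Navas}, and Zimmer's conjecture, now known in many cases \cite{BFH}, excludes infinite area preserving actions of higher rank lattices on surfaces. On surfaces of higher genus, even actions with ordinary spectral gap were found only recently, by Arzhantseva, Kielak, de Laat and Sawicki \cite{AKLS}, and these are actions by Lipschitz homeomorphisms.

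The aim of this article is to determine which manifolds give rise to superexpanders. The answer is that all of them do.

\begin{thmA}\label{thm:manifolds}
Let $M$ be a closed connected Riemannian manifold of dimension at least two. There is a finitely generated group of volume preserving $C^\infty$ diffeomorphisms of $M$ whose action has $E$-spectral gap for every Banach space $E$ of nontrivial type. The generators can be chosen in any $C^\infty$ neighbourhood of the identity. Every diverging sequence of level sets of the warped cone is uniformly quasi-isometric to a sequence of graphs that is an expander with respect to all such $E$.
\end{thmA}

To our knowledge, this is new for general $M$ even when $E=\RR$. On the circle, a group that preserves length is virtually abelian and cannot have spectral gap. This obstruction disappears once the measure may be distorted.

\begin{thmA}\label{thm:circle}
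There are a rotation $\rho$ of finite order and a $C^\infty$ diffeomorphism $\tau$ of $\TT=\RR/\ZZ$ with the following property. For every Banach space $E$ of nontrivial type there is a constant $C$ such that all $f\in L^2(\TT;E)$ satisfy
\[
 \norm[\Big]{f-\int_\TT f}\leq C\big(\norm{f-f\circ\rho}+\norm{f-f\circ\tau}\big).
\]
\end{thmA}

The one-dimensional case has a combinatorial meaning. A graph on $\{1,\dots,n\}$ is \emph{$D$-monotone} if there are $D$ strictly increasing partial maps $h$ of this set such that the edges are the pairs $\{i,h(i)\}$. Monotone expanders yield dimension expanders over every field \cite{DS}, but the usual probabilistic argument does not produce them. Dvir and Shpilka \cite{DS} obtained logarithmic degree, and Dvir and Wigderson \cite{DW} iterated logarithmic degree. Bounded degree was achieved by Bourgain \cite{Bourgain} and Bourgain and Yehudayoff \cite{BY} (see also \cite{BISG}). Their proof concerns scalar functions and rests on a product theorem in $\mathrm{SL}_2(\RR)$ and the discretised sum-product theorem.

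\begin{thmA}\label{thm:monotone}
For every $n$ there is a $12$-monotone graph $\CG_n$ on $n$ vertices such that $(\CG_n)$ is an expander with respect to every Banach space of nontrivial type.
\end{thmA}

Theorem \ref{thm:monotone} contains the existence statements of both Lafforgue and Bourgain--Yehudayoff. The only deep result in its proof is Pisier's theorem on holomorphic semigroups \cite{Pisier}. For ordinary monotone expanders even this is unnecessary (Remark \ref{rem:scalar}).

Let us describe the method and its sources. We cut the binary expansion of a point into longer and longer blocks. The map $\tau$ reads a label from each block and uses it to translate the next block twice, once before and once after that block is read in turn. This is an infinite iteration of the zigzag product of Reingold, Vadhan and Wigderson \cite{RVW}. Iterating a graph product on Cayley graphs of cyclic groups is also the approach of Dvir and Wigderson \cite{DW}. The translations come from short lists that imitate the uniform measure in every space of nontrivial type, and we construct these by the interpolation argument that Mendel and Naor \cite[Section 5]{MN} use on the discrete cube.

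Two features make the iteration work. First, the lists improve from one block to the next, so the errors are summable in operator norm. There is thus no need to restore the gap by taking powers, which is the step that requires uniform convexity in \cite{MN}. Second, each label occupies only a vanishing proportion of its block. The translations are then far smaller than the intervals on which they are constant, and they can be joined into a smooth map. The resulting limit of periodic maps is in the spirit of Anosov and Katok \cite{AK}.

We do not know whether our actions can be made essentially free or real analytic. The proof uses the linear structure of the target, and it does not settle whether there are expanders with respect to all CAT(0) spaces (see \cite{EMN}).

Section \ref{sec:prelim} collects the definitions and the results that we quote. The short lists are constructed in Section \ref{sec:lists}. In Section \ref{sec:tori} we construct actions on tori and prove Theorem \ref{thm:circle}. Theorems \ref{thm:manifolds} and \ref{thm:monotone} are deduced in Section \ref{sec:manifolds}.

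\section{Preliminaries}\label{sec:prelim}
Smooth means $C^\infty$, and $\log$ is the natural logarithm. We give $\RR^d$ the supremum norm and write $e_1,\dots,e_d$ for its standard basis. Banach spaces are complex. This is no loss, since complexification preserves type.

\subsection{Expanders and superexpanders}\label{subsec:expanders}
Let $(\CG_n)$ be a sequence of finite graphs of uniformly bounded degree, with vertex sets $V_n$ such that $\abs{V_n}\to\infty$. It is an \emph{expander with respect to} a Banach space $E$ if there is a constant $\gamma$ such that
\[
 \frac{1}{\abs{V_n}^2}\sum_{v,w\in V_n}\norm{f(v)-f(w)}^2\leq\frac{\gamma}{\abs{V_n}}\sum_{v\sim w}\norm{f(v)-f(w)}^2
\]
for all $n$ and all $f\colon V_n\to E$. The last sum runs over ordered pairs of adjacent vertices. For the scalars this is the usual notion of expander. A \emph{superexpander} is an expander with respect to every uniformly convex space.

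The inequality implies that the graphs do not embed coarsely into $E$. Indeed, most pairs of vertices are far apart, while their images under a $1$-Lipschitz map are at bounded distance on average. So this is the stronger of the two definitions of superexpander discussed in \cite{dLV}.

\subsection{Banach spectral gap}
Let $(X,\nu)$ be a probability space and let $\Gamma$ be a group generated by a finite set $S$. Suppose that $\Gamma$ acts measurably on $X$ and that each element distorts $\nu$ by a bounded factor. We say that the action has \emph{$E$-spectral gap} if there is a constant $C$ such that
\[
 \norm[\Big]{f-\int_X f\,d\nu}\leq C\sum_{s\in S}\norm{f-f\circ s}
\]
for every $f$ in the Bochner space $L^2(X,\nu;E)$. For measure preserving actions this agrees with the definition in \cite{NS,dLV}. By the triangle inequality, the property does not depend on $S$ and passes to larger finitely generated groups.

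\subsection{Approximating graphs and warped cones}\label{subsec:cones}
Let $\CP$ be a finite measurable partition of $X$. Its \emph{approximating graph} has vertex set $\CP$, with an edge between $R$ and $R'$ whenever $\nu(R\cap s^{-1}R')>0$ for some $s\in S$. The next lemma is standard (compare \cite{Sawicki,dLV}).

\begin{lem}\label{lem:graphs}
Let $(\CP_n)$ be partitions with $\abs{\CP_n}\to\infty$. Suppose that the measures of any two regions of $\CP_n$ have ratio at most a constant $K$, and that the approximating graphs have uniformly bounded degree. If the action has $E$-spectral gap, then these graphs form an expander with respect to $E$.
\end{lem}
\begin{proof}
Regard a function $f\colon\CP_n\to E$ as a step function on $X$. Each region has measure between $1/(K\abs{\CP_n})$ and $K/\abs{\CP_n}$. Hence
\[
 \frac{1}{\abs{\CP_n}^2}\sum_{R,R'}\norm{f(R)-f(R')}^2\leq 4K^2\norm[\Big]{f-\int_X f\,d\nu}^2
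\]
and, for each $s\in S$,
\[
 \norm{f-f\circ s}^2\leq\frac{K}{\abs{\CP_n}}\sum_{R\sim R'}\norm{f(R)-f(R')}^2.
\]
The spectral gap links the two estimates.
\end{proof}

Now let $\Gamma$ act smoothly on a closed connected Riemannian manifold $M$, with its normalised volume. The \emph{level set} at height $t\geq1$ of the warped cone is $M$ with the largest metric that is at most $t$ times the Riemannian one and in which each $s\in S$ moves points by at most $1$. Let $\CP_t$ be the Voronoi partition of a maximal $\frac1t$-separated set. Its regions have uniformly comparable measures. After joining neighbouring regions by additional edges, its approximating graph has uniformly bounded degree and is uniformly quasi-isometric to the level set \cite[Section 6]{Vigolo}. By Lemma \ref{lem:graphs}, the last assertion of Theorem \ref{thm:manifolds} therefore follows from the first.

\subsection{Type and holomorphic semigroups}
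A Banach space $E$ has \emph{nontrivial type} if there are $p>1$ and $C$ such that $\mathbb{E}\norm{\sum_i\varepsilon_ix_i}\leq C(\sum_i\norm{x_i}^p)^{1/p}$ for all finite families $(x_i)$ in $E$, where the $\varepsilon_i$ are independent uniform signs. Equivalently, $E$ does not contain the spaces $\ell^1_n$ uniformly. Every uniformly convex space has this property. We use the following result.

\begin{thm}[Pisier {\cite[Theorem 1.2]{Pisier}}]\label{thm:pisier}
Let $G$ be a compact abelian group and let $(\nu_t)_{t\geq0}$ be a weakly continuous convolution semigroup of symmetric probability measures on $G$. If $E$ has nontrivial type, then the semigroup of convolution operators on $L^2(G;E)$ extends to a bounded holomorphic function on a sector $\{z\neq0 : \abs{\arg z}<\phi\}$ with $\phi>0$.
\end{thm}

\section{Sparse averages on cyclic groups}\label{sec:lists}
For a function $f$ on an abelian group, write $T_af(x)=f(x+a)$. Let $\Pi_n$ be the operator that replaces a function on $\ZZ/2^n\ZZ$ by its mean. For $n\geq2$, set
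\[
 L_n=2^{\lceil n/(\log n)^2\rceil}.
\]

\begin{prop}\label{prop:lists}
For each $n\geq2$ there is a list $s_{n,1},\dots,s_{n,L_n}$ of elements of $\ZZ/2^n\ZZ$, containing $0$ and $1$, such that the following holds. For every Banach space $E$ of nontrivial type there is a constant $C_E$ with
\[
 \norm[\bigg]{\frac{1}{L_n}\sum_{p=1}^{L_n}T_{s_{n,p}}-\Pi_n}\leq\frac{C_E}{n}\qquad\text{for all }n\geq 2,
\]
where the operator norm is taken on $\ell^2(\ZZ/2^n\ZZ;E)$.
\end{prop}
\begin{proof}
Choose $a_1,\dots,a_{8n}$ independently and uniformly in $\ZZ/2^n\ZZ$. For a nontrivial character $\chi$, Hoeffding's inequality shows that the average of the numbers $\operatorname{Re}\chi(a_i)$ exceeds $\frac12$ with probability at most $e^{-n}$. Since $2^ne^{-n}<1$, we can fix the $a_i$ so that
\[
 \Delta_n=I-\frac{1}{16n}\sum_{i=1}^{8n}(T_{a_i}+T_{-a_i})
\]
has eigenvalue at least $\frac12$ at every nontrivial character.

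Consider the entire function $\Psi_n(z)=e^{-z\Delta_n}-\Pi_n$, with values in the operators on $\ell^2(\ZZ/2^n\ZZ;E)$. The projection associated with a character has norm at most one on this space. Hence
\begin{equation}\label{eq:large.time}
 \norm{\Psi_n(t)}\leq 2^ne^{-t/2}\leq e^{-n}\qquad\text{for real }t\geq4n.
\end{equation}
Apply Theorem \ref{thm:pisier} to the group $\prod_{n\geq2}\ZZ/2^n\ZZ$ and the product of the semigroups $e^{-t\Delta_n}$, and restrict to functions of one coordinate. We obtain $\phi\in(0,\frac\pi2)$ and $K\geq1$, independent of $n$, such that $\norm{\Psi_n(z)}\leq K$ whenever $\abs{\arg z}\leq\phi$.

The map $\zeta\mapsto4n(\sin\zeta)^{2\phi/\pi}$ is continuous on the strip $0\leq\operatorname{Re}\zeta\leq\frac\pi2$ and holomorphic in its interior. It takes values in this sector, and it sends the line $\operatorname{Re}\zeta=\frac\pi2$ into $[4n,\infty)$. By \eqref{eq:large.time} and the three lines theorem, its composition with $\Psi_n$ has norm at most $Ke^{-2n\zeta/\pi}$ at real points $\zeta$. As $\zeta\geq\sin\zeta$, this gives
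\[
 \norm{\Psi_n(t)}\leq K\exp\Big(-\frac{2n}{\pi}\Big(\frac{t}{4n}\Big)^{\pi/(2\phi)}\Big)\qquad\text{for }0<t\leq4n.
\]
Take $t=n/(\log n)^4$. For large $n$ the right-hand side is at most $1/n$.

It remains to replace $e^{-t\Delta_n}$ by the average over a list. We have $e^{-t\Delta_n}=\sum_a\nu(a)T_a$, where $\nu$ is the law of a random walk with steps $\pm a_i$ after a Poisson number of steps with mean $t$. This number exceeds $3t$ with probability at most $e^{-t}$. The set $F$ of points reached in at most $3t$ steps satisfies
\[
 \abs F\leq(16n+1)^{3t}=\exp\big(O(n/(\log n)^3)\big).
\]
Form a list from $\lfloor(L_n-2)\nu(a)\rfloor$ copies of each $a\in F$, append $0$ and $1$, and pad it with zeros to length $L_n$. This list does not depend on $E$. The $\ell^1$-distance from its empirical measure to $\nu$ is at most
\[
 2\big(e^{-t}+(\abs F+2)/L_n\big)=O(1/n),
\]
and this also bounds the norm of the difference of the two operators. Small values of $n$ are absorbed into $C_E$.
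\end{proof}

\begin{rem}\label{rem:scalar}
If $E$ is a Hilbert space, the norm in Proposition \ref{prop:lists} is the largest modulus of a nontrivial Fourier coefficient. A random list, with two entries replaced by $0$ and $1$, then works by Hoeffding's inequality alone. The rest of the article uses nothing about $E$ beyond the conclusion of the proposition.
\end{rem}

\section{Actions with spectral gap on tori}\label{sec:tori}
Fix $d\geq1$ and a permutation $\pi$ of $\{1,\dots,d\}$, without fixed points if $d\geq2$. We first construct a sequence of diffeomorphisms $\tau_k$ of $\TT^d=\RR^d/\ZZ^d$, each of which is assembled from translated copies of the next.

\subsection{The construction}Let $k_0$ be a large integer, to be fixed below, and let $\delta_0=1$. For $k\geq1$, put
\[
 n_k=(k+k_0)!,\qquad\delta_k=2^{-n_k}\delta_{k-1},\qquad\ell_k=\delta_{k-1}/L_{n_{k+1}}^2,\qquad\eta_k=2^{-k-2}\ell_k.
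\]
The numbers $\delta_k$, $\ell_k$ and $\eta_k$ are powers of two. They will be a period, the length of a cell and the width of a margin, respectively. For large $k_0$ we have $\log n_{k+1}\geq k+k_0$, and therefore
\[
 \log_2(1/\eta_k)=n_1+\dots+n_{k-1}+2\log_2L_{n_{k+1}}+k+2\leq\frac{10\,n_k}{k+k_0}.
\]
Since $\delta_k\leq2^{-n_k}$, it follows that for every $r\geq0$,
\begin{equation}\label{eq:scales}
 \sum_{k\geq1}\delta_k\eta_k^{-r}\ \text{ is finite and tends to $0$ as $k_0\to\infty$.}
\end{equation}
In particular, we may assume that $6\delta_k\leq\eta_k$ for all $k$.

Write $s_1,\dots,s_L$ for the list of Proposition \ref{prop:lists} with $n=n_{k+1}$, and represent its entries by integers in $[0,2^{n_{k+1}})$. Divide $[0,\delta_{k-1})$ into $L^2$ intervals of length $\ell_k$, label them bijectively by the pairs $(p,p')\in\{1,\dots,L\}^2$, and extend this division periodically to $\RR$. We call these intervals the \emph{$k$-cells}.

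Consider the two step functions that take the values $\delta_{k+1}s_p$ and $\delta_{k+1}s_{p'}$ on the cells labelled $(p,p')$. Convolving them with a fixed smooth probability density, rescaled to have support in $[-\eta_k/2,\eta_k/2]$, gives smooth $\delta_{k-1}$-periodic functions
\[
 \varphi_k,\psi_k\colon\RR\to[0,\delta_k].
\]
They agree with the step functions at distance at least $\eta_k/2$ from the endpoints of the cells, and their $r$-th derivatives are bounded by $C_r\delta_k\eta_k^{-r}$.

Let $\beta_k$ be the composition of the $d$ maps
\[
 x\longmapsto x+\varphi_k(x_i)\,e_{\pi(i)},\qquad i=1,\dots,d,
\]
and define $\alpha_k$ in the same way from $\psi_k$. We call the factors of the maps $\alpha_k$ and $\beta_k$ \emph{elementary}. For $d\geq2$ they are shears, and so they preserve volume. Using \eqref{eq:scales}, we fix $k_0$ so large that the sum of $\norm{Dg-I}_\infty$ over all elementary maps $g$ is at most $\frac13$.

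Remove an interval of length $\eta_k$ from both ends of each $k$-cell. A product of $d$ of the resulting half-open intervals is called a \emph{$k$-core}. It is a union of cubes of the grid $\delta_k\ZZ^d$. The $k$-cores occupy a proportion
\[
 \theta_k=(1-2^{-k-1})^d
\]
of $\TT^d$. To the core whose factors have labels $(p_1,p_1'),\dots,(p_d,p_d')$ we attach the vectors
\begin{equation}\label{eq:labels}
 u=\delta_{k+1}\sum_{i=1}^ds_{p_i}e_{\pi(i)},\qquad v=\delta_{k+1}\sum_{i=1}^ds_{p_i'}e_{\pi(i)}.
\end{equation}

\begin{lem}\label{lem:limit}
For every $k\geq1$, the limit
\[
 \tau_k=\lim_{m\to\infty}\alpha_k\circ\alpha_{k+1}\circ\dots\circ\alpha_m\circ\beta_m\circ\dots\circ\beta_{k+1}\circ\beta_k
\]
exists and is a smooth diffeomorphism of $\RR^d$ with the following properties.
\begin{enumerate}
 \item[(i)] It commutes with the translations in $\delta_{k-1}\ZZ^d$, moves points by at most $3\delta_k$, and satisfies $\norm{D\tau_k-I}_\infty\leq\frac12$. If $d\geq2$, it preserves volume.
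 \item[(ii)] On a $k$-core with attached vectors $u$ and $v$, we have
 \[
  \tau_k(x)=\tau_{k+1}(x+u)+v.
 \]
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be a finite composition of elementary maps, each used at most once. Then $\norm{DG-I}_\infty\leq e^{1/3}-1<\frac12$. We claim that for every $r\geq2$ the derivative $D^rG$ is bounded independently of $G$. Assume this for all smaller orders. If $g$ is a further elementary map, the chain rule gives
\[
 \norm{D^r(g\circ G)}_\infty\leq\big(1+\norm{Dg-I}_\infty\big)\norm{D^rG}_\infty+C\norm{g-\id}_{C^r},
\]
with $C$ independent of $g$ and $G$. The numbers $\norm{g-\id}_{C^r}$ are summable by \eqref{eq:scales}, so the claim follows.

Each of $\alpha_m$ and $\beta_m$ moves points by at most $\delta_m$. Consecutive terms of the sequence defining $\tau_k$ thus differ by at most $3\delta_m$, and the sequence converges uniformly. By the bounds on the derivatives, it converges in $C^\infty$. The properties in (i) pass to the limit, since $2\sum_{m\geq k}\delta_m\leq3\delta_k$. The bound on $D\tau_k-I$ shows that $\tau_k$ is a diffeomorphism.

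We have $\tau_k=\alpha_k\circ\tau_{k+1}\circ\beta_k$. While this composition is applied to a point $x$ of a core, one factor at a time, the point stays within $3\delta_k\leq\eta_k/2$ of $x$. So $\varphi_k$ and $\psi_k$ are only evaluated where they take the values prescribed by the labels of the core. Hence $\beta_k$ adds $u$ and $\alpha_k$ adds $v$, which is (ii).
\end{proof}

\subsection{The spectral gap}
Fix a Banach space $E$ of nontrivial type. All operators below act on $L^2(\TT^d;E)$. Let $P_k$ be the average of the translations $T_w$ with $w\in(\delta_k\ZZ/\ZZ)^d$. It is a projection of norm one onto the $\delta_k$-periodic functions. Let $P_\infty f$ be the mean of $f$. Then $P_kf\to P_\infty f$ for every $f$, since this is true for continuous functions. Finally, let
\[
 U_kf=f\circ\tau_k.
\]
By Lemma \ref{lem:limit}(i), we have $\norm{U_k}\leq2$, and $U_{k+1}$ commutes with all translations in $\delta_k\ZZ^d$.

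\begin{prop}\label{prop:telescope}
The operators $R_k=P_kU_kP_k$ converge to $P_\infty$ in operator norm.
\end{prop}
\begin{proof}
Let $A_k$ be the average of $T_u$ over all choices of $p_1,\dots,p_d$ in \eqref{eq:labels}. It is a product of $d$ commuting averages, one in each direction. In each direction, the group $\delta_{k+1}\ZZ/\delta_k\ZZ\cong\ZZ/2^{n_{k+1}}\ZZ$ acts freely on $(\RR/\delta_k\ZZ)^d$. Applying Proposition \ref{prop:lists} on each orbit, and treating the directions one at a time, we get
\begin{equation}\label{eq:sparse}
 \norm{A_kP_k-P_{k+1}}\leq dC_E/n_{k+1}.
\end{equation}

Let $W\subset\TT^d$ be the union of the $k$-cores, and let $g$ be $\delta_k$-periodic. By Lemma \ref{lem:limit}(ii), on a core with attached vectors $u$ and $v$ the function $U_kg$ coincides with $T_uU_{k+1}T_vg$. The latter function is again $\delta_k$-periodic. Every orbit of $(\delta_k\ZZ/\ZZ)^d$ has the same number of points in each core, and all choices of labels occur equally often among the cores. Therefore
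\[
 P_k(1_W\,U_kg)=\theta_kA_kU_{k+1}A_kg.
\]
A proportion $1-\theta_k$ of each orbit lies outside $W$, so the Cauchy--Schwarz inequality gives
\[
 \norm{P_k\big((1-1_W)U_kg\big)}\leq\sqrt{1-\theta_k}\,\norm{U_kg}\leq2\sqrt{1-\theta_k}\,\norm g.
\]
As $P_k$ commutes with $A_k$ and $U_{k+1}$, these two formulas imply
\[
 \norm{R_k-(A_kP_k)U_{k+1}(A_kP_k)}\leq4\sqrt{1-\theta_k}.
\]
Together with \eqref{eq:sparse}, this yields
\[
 \norm{R_k-R_{k+1}}\leq4\sqrt{d\,2^{-k-1}}+4dC_E/n_{k+1}.
\]
The right-hand side is summable, so $(R_k)$ converges in norm. Its limit is $P_\infty$, because
\[
 R_kf-P_\infty f=P_kU_k(P_kf-P_\infty f)\longrightarrow0
\]
for every $f$.
\end{proof}

The proposition gives a gap for $\tau_k$ on $\delta_k$-periodic functions as soon as $k$ is large, where how large depends on $E$. To obtain a single action for all $E$, we show that $\tau_1$ controls every $\tau_k$. Set
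\[
 D_k(f)=\norm{f-P_kf}+\norm{f-U_kf}.
\]
Since $\norm{I-U_k}\leq3$, we have
\begin{equation}\label{eq:periodise}
 \norm{P_kf-U_kP_kf}\leq3D_k(f).
\end{equation}

\begin{lem}\label{lem:descent}
For every $k\geq1$ there is a constant $K_k$ such that $D_{k+1}(P_kf)\leq K_kD_k(f)$ for all $f$.
\end{lem}
\begin{proof}
Put $g=P_kf$, and let $\omega$ be the volume of a $k$-core. Consider a core $B$ with attached vectors $u$ and $v$. The function $g-T_uU_{k+1}T_vg$ is $\delta_k$-periodic, and it equals $g-U_kg$ on $B$, which is a union of period cubes. By \eqref{eq:periodise},
\[
 \norm{g-T_uU_{k+1}T_vg}\leq3\omega^{-1/2}D_k(f).
\]
The list contains $0$ and $1$, so we may take $v=0$ and either $u=0$ or $u=\delta_{k+1}e_i$. The first choice bounds $\norm{g-U_{k+1}g}$. The two choices together give
\[
 \norm{g-T_{\delta_{k+1}e_i}g}\leq6\omega^{-1/2}D_k(f)\qquad\text{for }i=1,\dots,d.
\]
These translations generate the finite group over which $P_{k+1}$ averages. Hence $\norm{g-P_{k+1}g}$ is also at most a constant multiple of $D_k(f)$.
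\end{proof}

The case $d=1$ of the next result is Theorem \ref{thm:circle}.

\begin{thm}\label{thm:tori}
Let $\Gamma$ be the group generated by $\tau_1$ and the translations by $\delta_1e_1,\dots,\delta_1e_d$. Its action on $\TT^d$ has $E$-spectral gap for every Banach space $E$ of nontrivial type.
\end{thm}
\begin{proof}
Given $E$, use Proposition \ref{prop:telescope} to choose $k$ with $\norm{R_k-P_\infty}\leq\frac12$. Let $f$ have mean zero, and put $f_j=P_jf$, so that $f_0=f$ and $f_j=P_jf_{j-1}$. By Lemma \ref{lem:descent}, there is a constant $K$, depending only on $k$ and $d$, such that
\[
 D_j(f_{j-1})\leq KD_1(f)\qquad\text{for }1\leq j\leq k.
\]
It follows that $\norm{f-f_k}\leq kKD_1(f)$. The function $f_k$ has mean zero and is fixed by $P_k$, so \eqref{eq:periodise} gives
\[
 \tfrac12\norm{f_k}\leq\norm{f_k-R_kf_k}\leq\norm{f_k-U_kf_k}\leq3KD_1(f).
\]
Thus $\norm f\leq(k+6)KD_1(f)$. Finally, the triangle inequality gives
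\[
 D_1(f)\leq\delta_1^{-1}\sum_{i=1}^d\norm{f-T_{\delta_1e_i}f}+\norm{f-f\circ\tau_1}.\qedhere
\]
\end{proof}

\section{From tori to manifolds and graphs}\label{sec:manifolds}
To pass to other manifolds, we cut the torus open and obtain an inequality on the cube $Q=[0,1)^d$. For a set $B$ of finite positive measure, we write $f_B$ for the mean of $f$ over $B$.

\begin{lem}\label{lem:local}
Let $d\geq2$. There is a finite set $H$ of diffeomorphisms of $\RR^d$, each the time-one map of a smooth compactly supported volume preserving isotopy, with the following property. For every Banach space $E$ of nontrivial type there is a constant $C$ such that all $f\in L^2(\RR^d;E)$ satisfy
\[
 \norm{f-f_Q}_{L^2(Q;E)}\leq C\sum_{h\in H}\norm{f-f\circ h}_{L^2(Q;E)}.
\]
\end{lem}
\begin{proof}
View each generator $g$ in Theorem \ref{thm:tori} as a diffeomorphism of $\RR^d$. It moves points by less than $1$. If we identify $\TT^d$ with $Q$, the induced map therefore agrees at each point with one of the maps $h=g+w$, where $w\in\{-1,0,1\}^d$. Theorem \ref{thm:tori}, applied to the restriction of $f$ to $Q$, gives the inequality for this finite family of maps $h$. It remains to modify them outside $Q$.

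Each $h$ preserves volume and orientation. The maps
\[
 x\longmapsto t\,h(0)+\frac{h(tx)-h(0)}{t},\qquad 0<t\leq1,
\]
extend smoothly to $t=0$ and join $Dh(0)$ to $h$. Since $\mathrm{SL}_d(\RR)$ is connected, there is a smooth path $(h_t)$ of volume preserving diffeomorphisms from the identity to $h$. Its generating vector field $X_t$ is divergence free. By the Poincar\'e lemma, $\iota_{X_t}\vol=d\omega_t$ for a smooth family of $(d-2)$-forms $\omega_t$.

Let $\chi$ be a smooth compactly supported function that equals $1$ near $\bigcup_th_t(\overline Q)$, and define $X_t'$ by $\iota_{X_t'}\vol=d(\chi\omega_t)$. This field is divergence free and compactly supported, and its time-one map agrees with $h$ on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
Let $d=\dim M$, and let $B\subset\RR^d$ be an open ball that contains $\overline Q$ and the supports of the isotopies in Lemma \ref{lem:local}.

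Near any point of $M$ there are coordinates in which the Riemannian measure is Lebesgue measure. To find them, start with any coordinates and replace the first one by the integral of the density in its direction. After a dilation and a translation, we obtain a smooth embedding $\kappa\colon B\to M$ that multiplies volume by a constant and sends the centre of $Q$ to the given point. For $h\in H$, the map $\kappa h\kappa^{-1}$ extends by the identity to a volume preserving diffeomorphism of $M$.

Choose finitely many such embeddings $\kappa_j$ so that the interiors of the sets $Q_j=\kappa_j(Q)$ cover $M$. Let $S$ consist of all the maps $\kappa_jh\kappa_j^{-1}$. Given $E$ of nontrivial type and $f\in L^2(M;E)$, put
\[
 D(f)=\sum_{s\in S}\norm{f-f\circ s}.
\]
By Lemma \ref{lem:local}, we have $\norm{f-f_{Q_j}}_{L^2(Q_j;E)}\leq CD(f)$ for every $j$. If $Q_i\cap Q_j$ has positive measure, it follows that
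\[
 \norm{f_{Q_i}-f_{Q_j}}\leq2C\,\vol(Q_i\cap Q_j)^{-1/2}D(f).
\]
Since $M$ is connected, any two of the sets $Q_j$ are linked by a chain of such overlaps. Hence $\norm{f-f_{Q_1}}\leq C'D(f)$, and so $\norm{f-f_M}\leq2C'D(f)$. The group generated by $S$ therefore acts with $E$-spectral gap.

By subdividing the isotopies, we can write each element of $S$ as a product of volume preserving diffeomorphisms in a given $C^\infty$ neighbourhood of the identity. These factors generate a group containing $S$, so its action has $E$-spectral gap as well. The assertion about the warped cone follows from Section \ref{subsec:cones}.
\end{proof}

\begin{rem}
On a closed connected symplectic manifold, the generators can be taken to be Hamiltonian. Indeed, let $\pi$ exchange conjugate coordinates, so that the elementary maps are symplectic. In Lemma \ref{lem:local} the path $(h_t)$ can then be chosen symplectic, and one cuts off its Hamiltonian instead of $\omega_t$. The charts are provided by Darboux's theorem.
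\end{rem}

We end by discretising the action on the circle.

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
Take $d=1$ in Theorem \ref{thm:tori}, and let $\CG_n$ be the approximating graph of the partition into the intervals $I_i=[\frac{i-1}{n},\frac in)$, $1\leq i\leq n$. By Lemma \ref{lem:graphs}, it suffices to show that $\CG_n$ is $12$-monotone, since this also bounds its degree.

Let $g$ be one of the two generators. Its derivative lies in $[\frac12,\frac32]$, so the image and the preimage of any $I_i$ each meet at most three intervals of the partition in positive measure. Cutting at $g^{-1}(0)$ divides $[0,1)$ into at most two intervals $J$ on which $g\colon J\to[0,1)$ is increasing.

For such a $J$, list the pairs $(i,j)$ for which $J\cap I_i\cap g^{-1}I_j$ has positive measure, in the order in which these sets occur along $J$. Both coordinates are nondecreasing along the list, and neither takes the same value more than three times. Taking every third term therefore splits the list into the graphs of three strictly increasing partial maps. This gives six maps for each generator and twelve in total.
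\end{proof}

\end{document}
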